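\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\B}{\mathcal B}
\newcommand{\HH}{\mathfrak H}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Formation of a condensate]{FORMATION OF A BOSE--EINSTEIN CONDENSATE FROM ARBITRARY INITIAL DATA IN THE GROSS--PITAEVSKII REGIME}
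\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bose--Einstein condensation, Gross--Pitaevskii, embedded eigenvalues}
\subjclass[2020]{35Q55, 81U10, 81V70}

\begin{abstract}
We prove that the Schr\"odinger dynamics of $N$ bosons, with repulsive interaction $N^2v(N(x-y))$ and a trap $U$ of finite depth, creates a condensate. For generic $U$ and $v$, of any size, and for every initial state, the particles which remain in the trap as $t\to\infty$ are completely condensed in a Gross--Pitaevskii ground state, up to an error which vanishes as $N\to\infty$. A macroscopic number of particles remain if the energy per particle is negative. The proof rests on a spectral theorem: for generic one-body and pair potentials, the Hamiltonian of any number of bosons or fermions has no embedded eigenvalues.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Psi(t)$ be a normalized, permutation symmetric solution of the Schr\"odinger equation $i\partial_t\Psi(t)=H_{N,N}\Psi(t)$ for $N$ bosons in $\R^3$, where
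\begin{equation}\label{H}
H_{n,N}=\sum_{j=1}^n\big(-\Delta_{x_j}+U(x_j)\big)+\sum_{1\le i<j\le n}v_N(x_i-x_j),\qquad v_N(x)=N^2v(Nx).
\end{equation}
The trap $U$ vanishes at infinity, so particles can leave it. For this reason we distinguish the particle number $n$ from the scaling parameter $N$. Let $\gamma^{(k)}_\Psi$ be the $k$-particle density matrix of $\Psi$, with trace one. Complete condensation in an orbital $\phi$ means that
\begin{equation}\label{BEC}
\gamma^{(k)}_{\Psi}\approx|\phi\ra\la\phi|^{\otimes k}\qquad\text{for large }N.
\end{equation}

In the stationary case, the ground state energy in a confining trap was found by Lieb, Seiringer and Yngvason \cite{LSY}, and \eqref{BEC} was proved for ground states by Lieb and Seiringer \cite{LS}; see also \cite{NRS}. In the time dependent case, Erd\H os, Schlein and Yau \cite{ESY} showed that \eqref{BEC} persists, with $\phi$ solving the Gross--Pitaevskii equation. Other proofs and rates are given in \cite{P,BOS,BS}, and a norm approximation is given in \cite{COS}.

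Much recent work concerns long times. For the Hartree--Fock--Bogoliubov system of \cite{GM}, which adds pair excitations to the condensate, global estimates uniform in $N$ were proved in \cite{CDGMZ} below the scaling \eqref{H}. Huang \cite{Hu}, whose paper is our starting point, reached that scaling for small $v$ and $U=0$. For long time approximations of the many-body dynamics itself we refer to \cite{P,CLS,NRaS,BBM}.

All of these dynamical results follow a condensate which is already present at time zero. In the laboratory the condensate is produced by evaporation \cite{An}: fast atoms escape from the trap and the others cool. Whether the Schr\"odinger equation does this cannot be decided on bounded time intervals. There, as $N\to\infty$, a state of bounded energy per particle is described by a statistical mixture of Gross--Pitaevskii solutions (see \cite{CHPS}), and an invertible flow does not merge different solutions.

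Condensation has been proved for effective equations. Escobedo and Vel\'azquez \cite{EV} did so for the Nordheim equation. Relaxation to a bound state of a nonlinear Schr\"odinger equation is known for small solutions \cite{TY,SW,CM}. We know of no earlier result in which the many-body dynamics generated by \eqref{H} creates a condensate. We prove such a result for arbitrary initial data.

We assume that
\begin{equation}\label{ass}
U\in\mathcal S(\R^3)\ \text{is real},\qquad v\in C^\infty(\R^3)\ \text{is real and radial},\qquad\supp v\subset\{|x|\le1\}.
\end{equation}
Let $\X$ be the Fr\'echet space of such pairs $(U,v)$, and let $\X_+$ be the closed subset where $v\ge0$. Both are complete metric spaces. A subset is \emph{residual} if it contains a countable intersection of open dense sets; such a subset is dense. We call $D=\sup(-U)\ge0$ the depth of the trap.

For $v\ge0$, $v\ne0$, let $\mathfrak a>0$ be the scattering length. That is, the solution of $-2\Delta f+vf=0$ which tends to one equals $1-\mathfrak a/|x|$ for $|x|\ge1$. Define
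\begin{equation}\label{GP}
\E_U(u)=\int|\nabla u|^2+U|u|^2+4\pi\mathfrak a|u|^4,\qquad e(m)=e_U(m)=\inf_{\|u\|_2^2\le m}\E_U(u).
\end{equation}
The infimum is attained by a unique nonnegative function $\phi_m$ (Lemma~\ref{lemGP}). To look only at the trapped particles we use
\[
\|\gamma\|_{(R)}=\Tr\big|1_R^{\otimes k}\,\gamma\,1_R^{\otimes k}\big|,
\]
where $1_R$ is the indicator function of $\{|x|\le R\}$. Our main result is the following.

\begin{theorem}\label{main}
There is a residual set $\mathcal G\subset\X_+$ such that the following holds for $(U,v)\in\mathcal G$. Let $\Psi\in L^2(\R^{3N})$ be normalized and symmetric, and let $\Psi(t)=e^{-itH_{N,N}}\Psi$. The probability that exactly $n$ particles lie in $\{|x|\le\sqrt t\}$ at time $t$ has a limit $p_n(\Psi)$ as $t\to\infty$. For all $k\ge1$ and $R>0$,
\begin{equation}\label{maineq}
\lim_{N\to\infty}\ \sup_{\Psi}\ \limsup_{t\to\infty}\Big\|\gamma^{(k)}_{\Psi(t)}-\sum_{n=0}^Np_n(\Psi)\,|\phi_{n/N}\ra\la\phi_{n/N}|^{\otimes k}\Big\|_{(R)}=0.
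\end{equation}
Moreover, there is a sequence $\delta_N\to0$, independent of $\Psi$, such that
\begin{equation}\label{mainen}
\sum_{n=0}^Np_n(\Psi)\,e(n/N)\le\frac1N\la\Psi,H_{N,N}\Psi\ra+\delta_N.
\end{equation}
\end{theorem}

Thus the number of particles that stay is random, but given this number they form a pure condensate in the Gross--Pitaevskii ground state. The inequality \eqref{mainen} forces many particles to stay when the energy is negative.

\begin{corollary}\label{cor}
{\rm (i)} Let $(U,v)\in\mathcal G$, $D>0$ and $\e>0$. Suppose that the normalized symmetric states $\Psi_N$ satisfy $\la\Psi_N,H_{N,N}\Psi_N\ra\le-\e DN$. Then $\phi_1\neq0$, and $\phi=\phi_1/\|\phi_1\|_2$ satisfies
\begin{equation}\label{frac}
\liminf_{N\to\infty}\ \liminf_{t\to\infty}\ \la\phi,\gamma^{(1)}_{\Psi_N(t)}\phi\ra\ge\e^2.
\end{equation}
{\rm (ii)} For every $\delta\in(0,1)$ there are a nonempty open set $\mathcal O\subset\X_+$ and states $\Psi_N$ with $\limsup_N\|\gamma^{(1)}_{\Psi_N}\|\le\delta$, such that \eqref{frac} holds with $\e^2=1-\delta$ for all $(U,v)\in\mathcal O\cap\mathcal G$.
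\end{corollary}

\begin{remark}
In (ii), no orbital initially holds more than a fraction $\delta$ of the particles, and in the end one orbital holds at least a fraction $1-\delta$. Theorem~\ref{main} requires no smallness of $U$ or $v$, and no assumption on the regularity, energy or correlations of $\Psi$. It has two limitations: the potentials are generic, and no relaxation time is obtained. We return to both in section 8.
\end{remark}

Let us describe the mechanism and the main difficulty. By asymptotic completeness, the particles that never leave end up in bound states of $H_{n,N}$. A bound state below the essential spectrum lacks the energy to expel even one particle. Its energy therefore exceeds the ground state energy by at most $D$. Since energies are of order $N$, such a state is condensed. Combining asymptotic completeness with the instability of excited states is a familiar idea in the theory of radiating atoms \cite{FGS}.

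The obstacle is the eigenvalues inside the essential spectrum. For $v=0$, every distribution of the particles over the levels of the trap gives an eigenvalue. We must exclude embedded eigenvalues for every $n$, far from any perturbative regime, with no knowledge of the eigenfunctions. To do so we may vary only a function of three variables and a function of one variable, and it is not clear that Fermi's golden rule detects such a small family of perturbations. We go to order $2n-1$ in perturbation theory instead. At that order, suitable oscillating one-body and pair potentials act together like an $n$-body potential concentrated at a single configuration.

The paper is organized as follows. Section 2 fixes notation and states the spectral result, Theorem~\ref{spec}, which is proved in sections 3 and 4. Section 5 shows that states of low energy are condensed. Theorem~\ref{main} and Corollary~\ref{cor} are proved in sections 6 and 7. Section 8 contains remarks on the hypotheses.

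\section{Notation and statement of the main spectral theorem}

In sections 2--4 we fix $n$ and $N$, and $v$ may change sign. Let $\HH$ be either the symmetric or the antisymmetric subspace of $L^2(\R^{3n})$, and let $H$ be $H_{n,N}$ acting on $\HH$. Write $\la x\ra=(1+|x|^2)^{1/2}$ and
\[
\|\varphi\|_k=\|\la x\ra^k\varphi\|_{L^2},\qquad\Y=\{\varphi\in\HH:\|\varphi\|_k<\infty\ \forall k\},\qquad\Y_H=\{\varphi\in\Y:H\varphi\in\Y\}.
\]
This meaning of $\|\cdot\|_k$ is used only in sections 2--4. The space $\Y$ is a Fr\'echet space. If $\varphi\in\Y_H$, then $\la x\ra^k\varphi\in H^2$ for all $k$, which justifies the integrations by parts below.

A cluster decomposition $a=(C_0;C_1,\dots,C_r)$, $r\ge1$, is a partition of $\{1,\dots,n\}$ into a possibly empty trapped cluster $C_0$ and nonempty free clusters $C_1,\dots,C_r$. Let $X_a\subset\R^{3n}$ be the subspace where $x_j=0$ for $j\in C_0$, and $x_i=x_j$ whenever $i,j$ lie in the same cluster. Write $x=x^a+x_a$ with $x_a\in X_a$ and $x^a\perp X_a$. Then
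\[
H_{n,N}=H^a-\Delta_{x_a}+I_a.
\]
Here $H^a$ acts on $L^2(X_a^\perp)$ and contains the pair potentials within clusters and the terms $U(x_j)$ with $j\in C_0$. The remaining potentials make up $I_a$. If $X_a^\perp=\{0\}$, then $H^a=0$ on $\mathbb C$. The set $\T$ of thresholds consists of all eigenvalues of all $H^a$, with no symmetry imposed.

\begin{theorem}\label{spec}
Let $\mathcal Z$ be $\X$ or $\X_+$. For a residual set of $(U,v)\in\mathcal Z$, and for all $n,N\ge1$, the operator $H_{n,N}$ on symmetric functions has no eigenvalue in its essential spectrum. The same is true on antisymmetric functions.
\end{theorem}

\begin{remark}
The closest earlier work is that of Agmon, Herbst and Skibsted \cite{AHS}. They proved the generic absence of embedded non-threshold eigenvalues for generalized $N$-body operators, in a class where the perturbation may be a decaying function of all coordinates, that is, an $n$-body force. As far as we know, the problem for one-body and pair potentials has been open. The use of Baire category and unique continuation goes back to their work.

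Producing a many-body term at high order from two-body terms is the idea behind the perturbative gadgets of \cite{KKR}. Extracting pointwise information from a multilinear coefficient is the idea behind higher order linearization in inverse problems \cite{KLU}.
\end{remark}

We use the following known facts, all valid under \eqref{ass}.

\medskip
\noindent(F1) \emph{The HVZ theorem with symmetry} \cite[Chapter XIII]{RS}. We have $\sigma_{\rm ess}(H)=[\Sigma,\infty)$ with $\Sigma=\min_a\Sigma_a$. Here $\Sigma_a$ is the bottom of the spectrum of $H^a$ on functions which have the symmetry of $\HH$ within each cluster. The analogous statement holds for the Hamiltonian of each cluster. Eigenfunctions below the essential spectrum decay exponentially.

\medskip
\noindent(F2) \emph{The Mourre estimate and its consequences} \cite{PSS,FH1,FH2}. The set $\T$ is closed. Eigenvalues outside $\T$ have finite multiplicity and accumulate only in $\T$, and their eigenfunctions decay exponentially. Neither $H$ nor any $H^a$ has positive eigenvalues. Let $Z=x\cdot\nabla+3n/2$. For $E\notin\T$ there are $c,C>0$ and a compact operator $K$ with
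\begin{equation}\label{mourre}
[H,Z]\ge c-C(H-E)^2-K.
\end{equation}
This follows from the usual form of the estimate, localized in energy, because $[H,Z]-2H$ is bounded.

\medskip
\noindent(F3) \emph{Unique continuation} \cite[Chapter XIII]{RS}. A solution of $(H_{n,N}-E)\zeta=0$ which vanishes on a nonempty open set vanishes identically.

\medskip
The potentials have bounded derivatives of all orders. By elliptic regularity, exponentially decaying eigenfunctions are therefore Schwartz functions.

The number $\Sigma$ is itself a threshold. Indeed, among the $a$ with $\Sigma_a=\Sigma$ choose one with $r$ maximal. By (F1), the lowest energy of each cluster is then a discrete eigenvalue, since otherwise that cluster could be split further. Hence
\begin{equation}\label{channel}
H^a\varphi^a=\Sigma\varphi^a
\end{equation}
for a Schwartz function $\varphi^a\neq0$ which has the symmetry of $\HH$ within each cluster.

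\section{Preliminary estimates for solutions to the eigenvalue equation}

In this section $E\notin\T$, and $P$ is the orthogonal projection onto $\ker(H-E)\subset\HH$. It has finite rank and a Schwartz kernel, so it also acts on tempered distributions. The first lemma uses the commutator computation of Froese and Herbst \cite{FH2}.

\begin{lemma}\label{apriori}
For every $k\ge1$ and $\varphi\in\Y_H$,
\begin{equation}\label{ap}
\|\varphi\|_k\le C_k\big(\|(H-E)\varphi\|_{k+1}+\|P\varphi\|\big).
\end{equation}
In particular, the map $\varphi\mapsto((H-E)\varphi,P\varphi)$ on $\Y_H$ has closed range in $\Y\times\Y$ and a continuous inverse into $\Y$. Also $(H-E)\Y_H$ is closed in $\Y$.
\end{lemma}

\begin{proof}
Let $F=k\log\la\delta x\ra$, so that $\nabla F=gx$ with $g=k\delta^2\la\delta x\ra^{-2}$. Put $\eta=e^F\varphi$ and $f=e^F(H-E)\varphi$. Then
\begin{equation}\label{conj}
(H-E)\eta=f+|\nabla F|^2\eta-(2gZ+x\cdot\nabla g)\eta.
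\end{equation}
The operator $Z$ is antisymmetric, and $2\re\la q\eta,Z\eta\ra=-\la\eta,(x\cdot\nabla q)\eta\ra$ for real $q$. Hence
\begin{align*}
\la\eta,[H,Z]\eta\ra&=2\re\la(H-E)\eta,Z\eta\ra\\
&=2\re\la f,Z\eta\ra-4\|g^{1/2}Z\eta\|^2+\big\la\eta,\big((x\cdot\nabla)^2g-x\cdot\nabla|\nabla F|^2\big)\eta\big\ra\\
&\le\tfrac14\|g^{-1/2}f\|^2+C_k\delta^2\|\eta\|^2.
\end{align*}

We have $2gZ+x\cdot\nabla g=2\nabla F\cdot\nabla+\Delta F$ and $\|\nabla\eta\|\le C(\|(H-E)\eta\|+\|\eta\|)$. So for small $\delta$, \eqref{conj} also gives $\|(H-E)\eta\|\le2\|f\|+C_k\delta\|\eta\|$. Insert both bounds into \eqref{mourre} and fix $\delta$ small. We obtain
\begin{equation}\label{precomp}
\|\eta\|^2\le C\|(H-E)\varphi\|_{k+1}^2+C|\la\eta,K\eta\ra|.
\end{equation}

If \eqref{ap} failed, there would be a sequence $\varphi_j$ with $\|e^F\varphi_j\|=1$ for which the right side of \eqref{ap} tends to zero. Every weak limit point of $\varphi_j$ lies in $\ker(H-E)\cap\ker P=\{0\}$. Thus $e^F\varphi_j\rightharpoonup0$, which contradicts \eqref{precomp}.
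\end{proof}

The next lemma is the only place where we use that $E$ is embedded.

\begin{lemma}\label{zeta}
If $E>\Sigma$, there is a smooth function $\zeta\ne0$, with the symmetry of $\HH$ and with all derivatives polynomially bounded, such that $(H-E)\zeta=0$ and $P\zeta=0$.
\end{lemma}

\begin{proof}
Take $a$ and $\varphi^a$ as in \eqref{channel}. Choose a unit vector $\theta_0\in X_a$ which places the free clusters at distinct points with positive first coordinate. For a permutation $\pi$ of the particles, we have $\pi\theta_0\ne-\theta_0$. Also $\pi\theta_0=\theta_0$ only if $\pi$ preserves every cluster.

Let $\sigma\ge0$, $\sigma\neq0$, be a smooth function on the unit sphere of $X_a$, supported very near $\theta_0$. Put
\[
w_0(x)=\varphi^a(x^a)\int e^{i\sqrt{E-\Sigma}\,\theta\cdot x_a}\sigma(\theta)\,d\theta.
\]
This function is bounded. It is not in $L^2$, because its Fourier transform in $x_a$ is a nonzero singular measure. By nonstationary phase and the decay of $\varphi^a$, it decays rapidly outside narrow cones around $\pm\theta_0$. Inside these cones $I_a$ decays rapidly. Therefore $(H_{n,N}-E)w_0=I_aw_0$ decays rapidly everywhere.

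Let $w$ be the symmetrization or antisymmetrization of $w_0$. Each term of this sum either equals $w_0$ or decays rapidly in the two cones. Hence $w\notin L^2$, while $f=(H-E)w\in\Y$. Integration by parts gives $Pf=0$.

Suppose first that $f=(H-E)\varphi$ with $\varphi\in\Y_H$. Then $\zeta_0=w-\varphi$ solves the equation and is not in $L^2$. Suppose next that $f$ is not in the closed subspace $(H-E)\Y_H$. Then the Hahn--Banach theorem gives $\zeta_0$, with the symmetry of $\HH$ and $\|\zeta_0\|_{-k}<\infty$ for some $k$, such that $(H-E)\zeta_0=0$ and $\la\zeta_0,f\ra\ne0$.

In both cases $\zeta=\zeta_0-P\zeta_0$ is nonzero. Interior elliptic estimates give the bounds on its derivatives.
\end{proof}

\section{Proof of Theorem~\ref{spec}}

There are countably many choices of $n$, $N$ and $\HH$, so we fix them. The set $\{v=0\}$ is nowhere dense. We cover the other pairs $(U,v)$ having an eigenvalue in $[\Sigma,\infty)$ by countably many nowhere dense sets.

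\medskip
\noindent\textbf{Step 1. Eigenvalues at thresholds.}
For a decomposition $a$ and an integer $M$, let $\mathcal C_{a,M}$ be the set of $(U,v)\in\mathcal Z$ with the following property. The operators $H$ and $H^a$ have a common eigenvalue $E\in[-M,M]$, with eigenfunctions $\psi$ and $\psi'$ of norm at most one. Moreover, each of $|\psi|^2$ and $|\psi'|^2$ has integral at least $1-\frac1{2n}$ over the ball of radius $M$.

These sets cover all pairs for which $H$ has an eigenvalue in $\T$. They are closed, by weak compactness in $H^2$ and Rellich's theorem.

Take $\chi\in C_c^\infty(\R^3)$ with $0\le\chi\le1$ and $\chi=1$ on $\{|x|\le M\}$. Suppose that $(U+s\chi,v)\in\mathcal C_{a,M}$ for uncountably many $s$, with data $E_s,\psi_s,\psi'_s$. By separability, there are $s$ and $s_l\ne s$ such that $(\psi_{s_l},\psi'_{s_l})\to(\psi_s,\psi'_s)$ in norm. The eigenvalue equations give
\[
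\frac{E_{s_l}-E_s}{s_l-s}=\frac{\la\psi_s,\sum_{j=1}^n\chi(x_j)\psi_{s_l}\ra}{\la\psi_s,\psi_{s_l}\ra}=\frac{\la\psi'_s,\sum_{j\in C_0}\chi(x_j)\psi'_{s_l}\ra}{\la\psi'_s,\psi'_{s_l}\ra}.
\]
The limit of the middle expression is at least $n-\frac12$. The limit of the last one is at most $|C_0|\le n-1$. This is a contradiction, so $\mathcal C_{a,M}$ has empty interior.

\medskip
\noindent\textbf{Step 2. A persistent eigenvalue has a Taylor series.}
Let $q,M$ be positive integers and let $J$ be a compact interval with rational endpoints. Let $\mathcal D=\mathcal D_{q,M,J}$ be the set of $(U,v)\in\mathcal Z$, $v\ne0$, for which $H$ has exactly one eigenvalue $E$ in $J$, and this eigenvalue has the following properties:
\begin{itemize}
\item $E>\Sigma$ and $E\notin\T$;
\item $E$ has multiplicity $q$;
\item every function in the eigenspace satisfies
\end{itemize}
\begin{equation}\label{unif}
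\|e^{|x|/M}\psi\|\le M\|\psi\|.
\end{equation}
By (F2) and $\Sigma\in\T$, these sets cover the remaining pairs. Suppose, for a contradiction, that the closure of $\mathcal D$ contains a nonempty open subset $\mathcal O$ of $\mathcal Z$. Fix $(U,v)\in\mathcal O\cap\mathcal D$, with its eigenvalue $E$, its projection $P$, and a normalized eigenfunction $\psi$.

Functions which are bounded in $H^2$ and satisfy \eqref{unif} form a precompact set in $\Y$. Therefore the Hamiltonian of every point of $\mathcal O$ has an eigenvalue in $J$, with a $q$-dimensional space of eigenfunctions satisfying \eqref{unif}.

Call an operator \emph{admissible} if it has one of the forms
\[
\sum_jg(x_j),\quad g\in C_c^\infty(\R^3),\qquad\text{or}\qquad\sum_{i<j}f(x_i-x_j),\quad f\in C_c^\infty(\{v_N\ne0\})\ \text{radial}.
\]
Let $A(s)$ be a linear combination of finitely many real admissible operators, with real coefficients $s=(s_1,s_2,\dots)$. For small $s$, the operator $H+A(s)$ is the Hamiltonian of a point of $\mathcal O$. This is also true when $\mathcal Z=\X_+$, by the support condition on $f$. Choose an eigenvalue $E(s)$ and a $q$-dimensional space as above.

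As $s\to0$, compactness and the definition of $\mathcal D$ show that $E(s)\to E$ and that these spaces converge to $\ker(H-E)$. So for small $s$ there is a unique $\psi(s)$ in the chosen space with $P\psi(s)=\psi$, and $\psi(s)\to\psi$ in $\Y$. We have
\begin{equation}\label{pert}
E(s)-E=\la\psi,A(s)\psi(s)\ra,\qquad(H-E)\psi(s)=\big(E(s)-E-A(s)\big)\psi(s).
\end{equation}

Suppose that $\psi(s)$ is a polynomial in $s$ up to an error $o(|s|^l)$ in $\Y$. By \eqref{pert}, first $E(s)$ and then $(H-E)\psi(s)$ are polynomials up to $o(|s|^{l+1})$. The Taylor coefficients of a function with values in a closed subspace lie in that subspace. Hence Lemma~\ref{apriori} shows that $\psi(s)$ is a polynomial up to $o(|s|^{l+1})$. By induction, $E(s)$ and $\psi(s)$ have Taylor series at $s=0$. The coefficients of $\psi(s)$ lie in $\Y_H$, and \eqref{pert} holds as an identity of formal power series.

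Now let $A_\ell$, $\ell\in\I$, be finitely many complex admissible operators. Apply the above to their real and imaginary parts, and substitute in the formal series so that $A(s)=\sum z_\ell A_\ell$. For $S\subset\I$, let $\psi_S$ and $E_S$ be the coefficients of $\prod_{\ell\in S}z_\ell$. Then $\psi_\emptyset=\psi$. For $S\ne\emptyset$, writing $F_S=\sum_{\ell\in S}A_\ell\psi_{S\setminus\ell}$, we have
\begin{equation}\label{rec}
(H-E)\psi_S=-F_S+\sum_{\emptyset\ne S'\subset S}E_{S'}\psi_{S\setminus S'},\qquad P\psi_S=0,\qquad E_S=\la\psi,F_S\ra.
\end{equation}

\medskip
\noindent\textbf{Step 3. Choice of the perturbations.}
Let $\Omega$ be the set of $y\in\R^{3n}$ such that $v_N(y_j-y_{j+1})\ne0$ for $1\le j<n$, and such that the distances $|y_i-y_j|$, $i<j$, are positive and pairwise different. It is open, and it is nonempty because $v\ne0$. Fix $y\in\Omega$ and define
\begin{gather*}
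\Theta_0(x)=\sum_{j=1}^{n-1}3^j|x_j-x_{j+1}|,\qquad\theta_j(z)=-\nabla_{x_j}\Theta_0(y)\cdot(z-y_j)+\tfrac12|z-y_j|^2,\\
\Theta(x)=\Theta_0(x)+\sum_{j=1}^n\theta_j(x_j).
\end{gather*}
Since $\Theta_0$ is convex, $y$ is the only critical point of $\Theta$, and it is nondegenerate.

Let $\I$ consist of the $n$ \emph{vertices} $j=1,\dots,n$ and the $n-1$ \emph{edges} $\bar\jmath$, where $\bar\jmath$ joins $j$ and $j+1$. Take $g_j\in C_c^\infty(\R^3)$ supported within $\delta$ of $y_j$, with $g_j(y_j)=1$. Take $f_j\in C_c^\infty(\R)$ supported within $\delta$ of $|y_j-y_{j+1}|$ and equal to one at that point. For a large parameter $\omega$, put
\[
A_j=\sum_{i}g_j(x_i)e^{i\omega\theta_j(x_i)},\qquad A_{\bar\jmath}=\sum_{i<i'}f_j(|x_i-x_{i'}|)\,e^{i\omega3^j|x_i-x_{i'}|}.
\]
For small $\delta$ these operators are admissible. They are bounded on every weighted space, uniformly in $\omega$.

A \emph{placement} $\alpha$ of a set $S\subset\I$ puts each vertex of $S$ on a particle and each edge of $S$ on a pair of distinct particles. Multiplying out,
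\[
\prod_{\ell\in S}A_\ell=\sum_\alpha G_\alpha e^{i\omega\Theta_\alpha},\qquad G_\alpha=\prod_{\ell\in S}G_{\alpha,\ell}.
\]
Here $G_{\alpha,\ell}$ is the cutoff of the label $\ell$, evaluated where $\alpha$ puts it, and $\Theta_\alpha$ is the sum of the corresponding phases. Let $K_\alpha=\bigcap_\ell\supp G_{\alpha,\ell}$. All derivatives of $\Theta_\alpha$ are bounded on $K_\alpha$.

Call $\alpha$ \emph{standard} if $S=\I$, the vertices are on different particles, and each edge $\bar\jmath$ is on the particles carrying $j$ and $j+1$. There are $n!$ standard placements. Their phases are the permutations of $\Theta$.

\begin{lemma}\label{phase}
If $\delta$ is small, then $|\nabla\Theta_\alpha|\ge1$ on $K_\alpha$ for every nonstandard placement of a nonempty set.
\end{lemma}

\begin{proof}
Suppose that $x\in K_\alpha$ and $|\nabla\Theta_\alpha(x)|<1$. The $g_j$ have disjoint supports, so each particle carries at most one vertex.

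An edge $\bar\jmath$ contributes a vector of length $3^j$ to the gradient in each of its two particles. A nonempty sum of vectors whose lengths are different positive powers of $3$ has length at least $3$. Thus a particle without a vertex carries no edge.

Every edge of $S$ therefore joins two particles which carry vertices, and these particles lie within $\delta$ of the corresponding points $y_i$. The distances $|y_i-y_{i'}|$ are all different. Hence the edge $\bar\jmath$ joins the particles carrying $j$ and $j+1$.

Consider the particle carrying a vertex $j\in S$. By the choice of $\theta_j$, the gradient in this particle equals, up to $O(\delta)$, minus the sum of the contributions at $y$ of the edges at $j$ which are missing from $S$. By the same lower bound, no edge at $j$ is missing. Since the chain is connected and $S\neq\emptyset$, we get $S=\I$, and $\alpha$ is standard.
\end{proof}

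\medskip
\noindent\textbf{Step 4. Expansion of the lower order coefficients.}
Write $\alpha\setminus\ell$ for the restriction of $\alpha$ to $S\setminus\ell$. For placements of proper subsets of $\I$, define positive functions on $K_\alpha$ by
\[
d_\emptyset=1,\qquad d_\alpha=|\nabla\Theta_\alpha|^{-2}\sum_{\ell\in S}d_{\alpha\setminus\ell}.
\]
We claim that for $\emptyset\ne S\subsetneq\I$, as $\omega\to\infty$,
\begin{equation}\label{wkb}
E_S=O(\omega^{-\infty}),\qquad\psi_S\sim\omega^{-2|S|}\sum_\alpha e^{i\omega\Theta_\alpha}\sum_{l\ge0}\omega^{-l}b_{\alpha,l}.
\end{equation}
The series is asymptotic in every norm $\|\cdot\|_k$. The $b_{\alpha,l}$ are Schwartz functions supported in $K_\alpha$ and independent of $\omega$, and
\begin{equation}\label{lead}
b_{\alpha,0}=(-1)^{|S|}d_\alpha G_\alpha\psi.
\end{equation}

We use induction on $|S|$, starting from $b_{\emptyset,0}=\psi$ and $b_{\emptyset,l}=0$ for $l>0$. By the induction hypothesis,
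\begin{equation}\label{FS}
F_S\sim\omega^{-2(|S|-1)}\sum_\alpha e^{i\omega\Theta_\alpha}\sum_{l\ge0}\omega^{-l}c_{\alpha,l},\qquad c_{\alpha,l}=\sum_{\ell\in S}G_{\alpha,\ell}\,b_{\alpha\setminus\ell,l}.
\end{equation}
Lemma~\ref{phase} and nonstationary phase give $E_S=\la\psi,F_S\ra=O(\omega^{-\infty})$. Hence \eqref{rec} reads $(H-E)\psi_S=-F_S+O(\omega^{-\infty})$. Define recursively, with $b_{\alpha,-1}=b_{\alpha,-2}=0$,
\[
|\nabla\Theta_\alpha|^2b_{\alpha,l}=-c_{\alpha,l}+i(2\nabla\Theta_\alpha\cdot\nabla+\Delta\Theta_\alpha)b_{\alpha,l-1}-(H_{n,N}-E)b_{\alpha,l-2}.
\]
This preserves the supports and gives \eqref{lead}.

Let $\tilde\psi$ be a partial sum of the series in \eqref{wkb}. It belongs to $\Y_H$, because the construction commutes with permutations. If enough terms are taken, $(H-E)(\psi_S-\tilde\psi)$ is smaller than any prescribed power of $\omega^{-1}$. Also $P\tilde\psi=O(\omega^{-\infty})$, by nonstationary phase. The constants in \eqref{ap} do not depend on $\omega$, so \eqref{wkb} follows.

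\medskip
\noindent\textbf{Step 5. The top coefficient.}
Pair \eqref{rec} for $S=\I$ with the function $\zeta$ of Lemma~\ref{zeta}. The left side vanishes, and so does $E_\I\la\zeta,\psi\ra$. By \eqref{wkb} we get
\begin{equation}\label{obst}
\la\zeta,F_\I\ra=O(\omega^{-\infty}).
\end{equation}

On the other hand, \eqref{FS} also holds for $S=\I$, since it involves only proper subsets. The nonstandard placements contribute $O(\omega^{-\infty})$, by Lemma~\ref{phase}. The standard ones contribute equally, by symmetry. For the placement $\alpha$ with $\Theta_\alpha=\Theta$, the amplitudes have compact support and
\[
c_{\alpha,0}(y)=\psi(y)\sum_{\ell\in\I}d_{\alpha\setminus\ell}(y).
\]
All terms of this sum are positive, so there is no cancellation. Stationary phase now gives
\[
\la\zeta,F_\I\ra=C_y\,e^{i\omega\Theta(y)}\,\omega^{-4(n-1)-3n/2}\big(\overline{\zeta(y)}\,\psi(y)+O(\omega^{-1})\big),\qquad C_y\ne0.
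\]

Comparing with \eqref{obst}, we find that $\overline\zeta\psi=0$ at every point of the open set $\Omega$. So one of $\zeta$ and $\psi$ vanishes on a nonempty open set, and by (F3) it vanishes identically. This contradiction shows that $\mathcal D$ is nowhere dense, and completes the proof. \qed

\section{Estimates for states of low energy}

From now on the particles are bosons, $v\ge0$ and $v\ne0$. Let $E_n=E_{n,N}(U)$ be the bottom of the spectrum of $H_{n,N}$, with $E_0=0$. The spectrum of each free cluster starts at zero, so (F1) gives $\Sigma=\min_{l<n}E_l$. Dropping the kinetic energy and the interactions of the last particle gives $E_n\ge E_{n-1}-D$. Therefore
\begin{equation}\label{gap}
E_n\le\inf\sigma_{\rm ess}(H_{n,N})=E_{n-1}\le E_n+D.
\end{equation}

We show that all states with energy in $[E_n,E_n+D]$ are condensed. For confining traps this is known \cite{LS,NRS}. Our trap does not confine and may be unable to hold all the mass, so we give a proof. As in \cite{NRS}, it combines the Feynman--Hellmann principle with the de Finetti theorem.

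\begin{lemma}\label{lemGP}
The problem \eqref{GP} has a unique nonnegative minimizer $\phi_m$, which is either zero or smooth and strictly positive. The function $e$ is continuous. The map $m\mapsto\phi_m$ is continuous in $L^2_{\rm loc}$ and pointwise nondecreasing. For real $f\in C_c^\infty$,
\begin{equation}\label{FH}
\frac d{d\e}\Big|_{\e=0}e_{U+\e f}(m)=\int f\phi_m^2.
\end{equation}
\end{lemma}

\begin{proof}
Minimizing sequences are bounded in $H^1$, and $\E_U$ is weakly lower semicontinuous since $U$ vanishes at infinity. This gives existence. The map $\rho\mapsto\E_U(\sqrt\rho)$ is strictly convex, which gives uniqueness and the convexity of $e$. Together with $-Dm\le e(m)\le0$, convexity implies that $e$ is continuous.

Smoothness and positivity follow from the Euler--Lagrange equation and the maximum principle. By weak compactness and uniqueness, the minimizer is continuous in $L^2_{\rm loc}$ with respect to $m$ and $\e$. Using the minimizers for $U$ and $U+\e f$ as trial functions for each other then gives \eqref{FH}.

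For monotonicity, let $m<m'$, $\rho=\phi_m^2$ and $\rho'=\phi_{m'}^2$. By uniqueness, $\int\rho\le\int\rho'$. Choose $\tau\in[0,\frac12]$ so that
\[
\rho_1=(1-\tau)\min(\rho,\rho')+\tau\max(\rho,\rho')
\]
has the same mass as $\rho$, and put $\rho_2=\rho+\rho'-\rho_1\ge\rho_1$. Taking the minimum and the maximum preserves the sum of the two energies. By convexity, the sum of the energies of $\rho_1,\rho_2$ is then at most that of $\rho,\rho'$. Uniqueness gives $\rho=\rho_1\le\rho_2=\rho'$.
\end{proof}

We use the theorem of Lieb, Seiringer and Yngvason \cite{LSY} in the following form. Let $V=U+(|x|-R)_+^2$. If $N\to\infty$ and $n/N\to m>0$, then
\begin{equation}\label{LSY}
N^{-1}E_{n,N}(V)\to\min\{\E_V(u):\|u\|_2^2=m\}.
\end{equation}
(The case $n/N\to m$ reduces to a fixed ratio by a dilation with factor tending to one. This changes $V$ by $o(1)(1+|x|^2)$.)

\begin{lemma}\label{energy}
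We have $\max_{0\le n\le N}|N^{-1}E_{n,N}(U)-e(n/N)|\to0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
It suffices to treat sequences with $n/N\to m$. The case $m=0$ follows from $-Dn\le E_n\le0$, so let $m>0$.

For the upper bound, take $u\in C_c^\infty$ with $0<\|u\|_2^2=m'<m$. Choose $R$ so that $V=U$ on $\supp u$, and let $n'=\lfloor m'N\rfloor$. By \eqref{gap}, $E_{n,N}(U)\le E_{n',N}(U)\le E_{n',N}(V)$ for large $N$. Hence \eqref{LSY} gives $\limsup N^{-1}E_{n,N}(U)\le\E_U(u)$. The infimum over such $u$ is $e(m)$.

For the lower bound, take a smooth partition $\chi^2+\eta^2=1$ with $\chi=1$ for $|x|\le R/2$ and $\chi=0$ for $|x|\ge R$. Apply the IMS formula to the partition $\prod_{j\in I}\chi(x_j)\prod_{j\notin I}\eta(x_j)$, $I\subset\{1,\dots,n\}$. Drop the kinetic energy and the interactions of the particles outside $I$. Since $U=V$ on $\supp\chi$,
\[
E_{n,N}(U)\ge\min_{l\le n}E_{l,N}(V)-N\Big(CR^{-2}+\sup_{|x|\ge R/2}|U|\Big).
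\]
By \eqref{LSY}, and by $E_{l,N}(V)\ge-Dl$ when $l=o(N)$, the minimum is at least $Ne(m)-o(N)$. Finally let $R\to\infty$.
\end{proof}

Write $(n)_k=n(n-1)\cdots(n-k+1)$. Terms containing $(n)_k$ are understood to be zero if $n<k$.

\begin{proposition}\label{static}
Let $\mathcal K_{n,N}$ be the spectral subspace of $H_{n,N}$ for the interval $[E_n,E_n+D]$. For all $k$ and $R$,
\[
\lim_{N\to\infty}\ \max_{n\le N}\ \sup_{\Phi\in\mathcal K_{n,N},\ \|\Phi\|=1}\Big\|\frac{(n)_k}{(N)_k}\gamma^{(k)}_\Phi-|\phi_{n/N}\ra\la\phi_{n/N}|^{\otimes k}\Big\|_{(R)}=0.
\]
\end{proposition}

\begin{proof}
It suffices to consider a sequence $\Phi\in\mathcal K_{n,N}$ with $n/N\to m$, and we may pass to subsequences. If $m=0$, both terms tend to zero. So let $m>0$, and write $H=H_{n,N}$ and $v_{ij}=v_N(x_i-x_j)$. Since $\la\Phi,H\Phi\ra\le D$,
\begin{equation}\label{bds}
\|\nabla_{x_1}\Phi\|\le C,\qquad\|v_{12}^{1/2}\Phi\|\le CN^{-1/2}.
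\end{equation}

We apply the weak quantum de Finetti theorem \cite{AN,LNR}. Along a subsequence, there is a probability measure $\mu$ on the unit ball of $L^2(\R^3)$ such that, for every $k$,
\begin{equation}\label{dF}
\gamma^{(k)}_\Phi\rightharpoonup\int|u\ra\la u|^{\otimes k}\,d\mu(u)\qquad\text{weak-$*$ in the trace class}.
\end{equation}
By \eqref{bds}, $\int\|u\|_{H^1}^2d\mu<\infty$. By \eqref{bds} and Rellich's theorem, \eqref{dF} also holds in $\|\cdot\|_{(R)}$. So it suffices to show that, for $\mu$-almost every $u$, the function $\sqrt m\,u$ equals $\phi_m$ up to a constant phase.

Let $\mathcal L$ be the set of bounded sequences $\Xi$ of symmetric $n$-body functions with $\la\Xi,(H-E_n)\Xi\ra=o(N)$. It is a vector space, because $H\ge E_n$. Let $(X,\xi)$ be one of the pairs
\[
X=f,\quad\xi=\int f\phi_m^2,\qquad\text{or}\qquad X=-i(A\cdot\nabla+\nabla\cdot A),\quad\xi=0,
\]
where $f$ is a real function and $A$ is a real vector field, both in $C_c^\infty$. We claim that
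\begin{equation}\label{var}
\Big\la\Xi',\Big(\frac1N\sum_jX_j-\xi\Big)\Xi\Big\ra\to0\qquad\text{for }\Xi,\Xi'\in\mathcal L.
\end{equation}

By polarization we may take $\Xi'=\Xi$. In the first case, $H+\e\sum f(x_j)\ge E_{n,N}(U+\e f)$. By Lemma~\ref{energy} this gives
\[
\frac\e N\Big\la\Xi,\sum_jf(x_j)\Xi\Big\ra\ge\big(e_{U+\e f}(m)-e_U(m)\big)\|\Xi\|^2-o(1).
\]
Use both signs of $\e$, and then \eqref{FH}. In the second case, the diamagnetic inequality gives $H+\e\sum X_j+\e^2\sum|A(x_j)|^2\ge E_n$. Hence $\e N^{-1}\la\Xi,\sum X_j\Xi\ra\ge-C\e^2-o(1)$ for both signs of $\e$. This proves \eqref{var}.

Next let $\Pi=(1-\tau\Delta)^{-2}$ with $\tau>0$, and put $B=\Pi X\Pi$ and $\B=\frac1n\sum_jB_j$. We show that $\B\Phi\in\mathcal L$. The operator $B$ is compact and self-adjoint, and it maps $L^2$ boundedly into $H^2\subset L^\infty$. Therefore $[-\Delta+U,B]$ is bounded. Since $\|v_N\|_1=\|v\|_1/N$, we also have $\|v_{12}^{1/2}B_1\|\le CN^{-1/2}$.

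Together with \eqref{bds}, the last bound gives $\|v_{12}^{1/2}\B\Phi\|\le CN^{-1/2}$, because $B_j$ commutes with $v_{12}$ for $j\geq3$. Consequently $|\la\B\Phi,[v_{12},B_1]\Phi\ra|\le C/N$. Summing over pairs,
\[
\la\B\Phi,(H-E_n)\B\Phi\ra=\la\B^2\Phi,(H-E_n)\Phi\ra+\la\B\Phi,[H,\B]\Phi\ra=O(1).
\]
Thus $\B\Phi\in\mathcal L$.

Apply \eqref{var} with $\Xi=\Phi$, and with $\Xi'=\Phi$ or $\Xi'=\B\Phi$. The terms in which $B$ and $X$ act on the same particle are $O(1/N)$. In the other terms we can pass to the limit by \eqref{bds} and \eqref{dF}, since $B$ and $(1-\Delta)^{-1/2}X(1-\Delta)^{-1/2}$ are compact. We obtain
\[
\int\big(m\la u,Xu\ra-\xi\big)d\mu=0,\qquad\int\la u,Bu\ra\big(m\la u,Xu\ra-\xi\big)d\mu=0.
\]
As $\tau\to0$, $\la u,Bu\ra\to\la u,Xu\ra$, and both are bounded by $C\|u\|_{H^1}$. Dominated convergence gives $\int(m\la u,Xu\ra-\xi)^2d\mu=0$.

Now let $f$ and $A$ run through countable dense families. For almost every $u$ we get
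\[
m|u|^2=\phi_m^2,\qquad\im(\bar u\nabla u)=0.
\]
If $\phi_m=0$, we are done. Otherwise $w=\sqrt m\,u/\phi_m$ lies in $H^1_{\rm loc}$ and has modulus one. Both the real and the imaginary part of $\bar w\nabla w$ vanish, so $w$ is constant.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $\mathcal G$ be the residual subset of $\X_+$ given by Theorem~\ref{spec}, with the pairs having $v=0$ removed. For $(U,v)\in\mathcal G$, Theorem~\ref{spec} and \eqref{gap} show that
\begin{equation}\label{key}
\text{every symmetric eigenfunction of }H_{n,N}\text{ belongs to }\mathcal K_{n,N}.
\end{equation}

A free cluster of two or more particles has no bound states. Indeed, its internal Hamiltonian is nonnegative with trivial kernel, and it has no positive eigenvalues by (F2).

For $I\subset\{1,\dots,N\}$, let $H_I$ be the operator $H_{|I|,N}$ in the variables $x_j$, $j\in I$. Let $T_I=-\sum_{j\notin I}\Delta_{x_j}$. Asymptotic completeness for short range potentials \cite{SS,Gr,DG} then takes the following form. Each $\Psi$ determines unique vectors $\Psi_I\in\mathcal H_{\rm pp}(H_I)\otimes L^2(\R^{3(N-|I|)})$ such that
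\begin{equation}\label{AC}
\Big\|\Psi(t)-\sum_I\Psi_I(t)\Big\|\to0,\qquad\Psi_I(t)=e^{-it(H_I+T_I)}\Psi_I.
\end{equation}
The map $\Psi\mapsto(\Psi_I)_I$ is unitary, and it intertwines $H_{N,N}$ with $\bigoplus_I(H_I+T_I)$. By uniqueness, a permutation $\pi$ maps $\Psi_I$ to $\Psi_{\pi I}$. In particular, $\Psi_I$ is symmetric in the variables in $I$.

Put $p_n=\sum_{|I|=n}\|\Psi_I\|^2$. Let $Q_I(t)$ be the indicator function of the event that the particles in $\{|x|\le\sqrt t\}$ are exactly those in $I$. Bound particles stay in a bounded region with probability close to one, uniformly in time. Free particles leave the ball of radius $\sqrt t$, by the dispersive estimate and density. Hence \eqref{AC} gives
\begin{equation}\label{Q}
\|Q_I(t)\Psi(t)-\Psi_I(t)\|\to0.
\end{equation}
This identifies $p_n$ with the limit $p_n(\Psi)$ in the theorem.

Let $O=1_R^{\otimes k}O1_R^{\otimes k}$ act on the first $k$ particles, with $\|O\|\le1$. For $t\ge R^2$ it commutes with every $Q_I(t)$, and $OQ_I(t)=0$ unless $I\supset\{1,\dots,k\}$. By \eqref{Q}, uniformly in $O$,
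\[
\la\Psi(t),O\Psi(t)\ra-\sum_{I\supset\{1,\dots,k\}}\la\Psi_I(t),O\Psi_I(t)\ra\to0.
\]

For $p_n>0$ and $|I|=n$, let $\Gamma_n(t)$ be the normalized state obtained from $\Psi_I(t)$ by tracing out the particles outside $I$. A fraction $(n)_k/(N)_k$ of the sets of size $n$ contain $\{1,\dots,k\}$. Therefore
\[
\Big\|\gamma^{(k)}_{\Psi(t)}-\sum_np_n\frac{(n)_k}{(N)_k}\gamma^{(k)}_{\Gamma_n(t)}\Big\|_{(R)}\to0\qquad(t\to\infty).
\]
By \eqref{key}, each $\Gamma_n(t)$ is a convex combination of pure states in $\mathcal K_{n,N}$. Proposition~\ref{static} now gives \eqref{maineq}.

Finally, $T_I\ge0$ and the intertwining property give $\la\Psi,H_{N,N}\Psi\ra\ge\sum_np_nE_{n,N}(U)$. So \eqref{mainen} follows from Lemma~\ref{energy}. \qed

\section{Estimates for the condensate fraction}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Since $e(m)\ge-D\|\phi_m\|_2^2$, \eqref{mainen} gives
\[
\sum_np_n\|\phi_{n/N}\|_2^2\ge\e-o(1).
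\]
By Lemma~\ref{lemGP}, $0\le\phi_m\le\phi_1$ for $m\le1$. Thus $\phi_1\ne0$, and $\la\phi,\phi_m\ra\ge\|\phi_m\|_2^2$ because $\|\phi_1\|_2\le1$. By Jensen's inequality,
\[
\sum_np_n\la\phi,\phi_{n/N}\ra^2\ge\e^2-o(1).
\]
Test \eqref{maineq} for $k=1$ against $1_R\phi$. Replacing $1_R\phi$ by $\phi$ costs at most $4\|(1-1_R)\phi\|_2$. Letting $R\to\infty$ gives \eqref{frac}.

(ii) Take $M\ge1/\delta$ normalized functions in $C_c^\infty(\{|x|<1\})$ with disjoint supports. Let $\Psi_N$ be the normalized symmetric product with $\lfloor N/M\rfloor$ or $\lceil N/M\rceil$ particles in each of them. Then $\|\gamma^{(1)}_{\Psi_N}\|\le\frac1M+\frac1N$. Each pair contributes at most $C_M\|v\|_1/N$ to the energy, so
\[
N^{-1}\la\Psi_N,H_{N,N}\Psi_N\ra\le\sup_{|x|\le1}U+C_M(1+\|v\|_1).
\]
Let $\mathcal O$ be the nonempty open set defined by
\[
\|v\|_1<1,\qquad\inf U>-D_0-1,\qquad\sup_{|x|\le1}U<-D_0+1.
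\]
If $D_0$ is large, then on $\mathcal O$ the energy per particle is at most $-\sqrt{1-\delta}\,(D_0+1)\le-\sqrt{1-\delta}\,D$. Now apply (i).
\end{proof}

\section{Remarks on genericity and on the order of limits}

Some condition on the potentials is necessary. If $v=0$ and $-\Delta+U$ has two bound states, a state with half of the particles in each is stationary and never condenses. The proof uses genericity only through \eqref{key}. We do not know whether Theorem~\ref{main} holds for every $(U,v)\in\X_+$ with $v\ne0$.

The argument gives no relaxation time. There can be no rate which is uniform in $\Psi$, since $e^{iTH_{N,N}}\Psi$ is an admissible initial state for every $T$. Finding the relaxation time of a given family of states, as a function of $N$, remains open.

The limit $t\to\infty$ is taken first, and this matters. Suppose that the Gross--Pitaevskii equation has a normalized stationary solution other than the ground state. By derivations such as \cite{P}, suitably prepared data condensed in this solution stay there on every bounded time interval as $N\to\infty$. By Theorem~\ref{main}, the particles which remain trapped nevertheless end up in a ground state. So the relaxation of all initial states is a property of the many-body dynamics which the limiting equation need not share.

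\begin{thebibliography}{99}
\bibitem{AHS} S. Agmon, I. Herbst and E. Skibsted, Perturbation of embedded eigenvalues in the generalized $N$-body problem, \emph{Comm. Math. Phys.} 122 (1989).
\bibitem{AN} Z. Ammari and F. Nier, Mean field limit for bosons and infinite dimensional phase-space analysis, \emph{Ann. Henri Poincar\'e} 9 (2008).
\bibitem{An} M. H. Anderson, J. R. Ensher, M. R. Matthews, C. E. Wieman and E. A. Cornell, Observation of Bose--Einstein condensation in a dilute atomic vapor, \emph{Science} 269 (1995).
\bibitem{BBM} N. Benedikter, C. Boccato and U. Morellini, Norm approximation with linear growth of error for bosonic dynamics in the mean-field regime, arXiv:2611.23493.
\bibitem{BOS} N. Benedikter, G. de Oliveira and B. Schlein, Quantitative derivation of the Gross--Pitaevskii equation, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{BS} C. Brennecke and B. Schlein, Gross--Pitaevskii dynamics for Bose--Einstein condensates, \emph{Anal. PDE} 12 (2019).
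\bibitem{COS} C. Caraci, J. Oldenburg and B. Schlein, Quantum fluctuations of many-body dynamics around the Gross--Pitaevskii equation, arXiv:2308.11687.
\bibitem{CHPS} T. Chen, C. Hainzl, N. Pavlovi\'c and R. Seiringer, Unconditional uniqueness for the cubic Gross--Pitaevskii hierarchy via quantum de Finetti, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{CDGMZ} J. Chong, X. Dong, M. Grillakis, M. Machedon and Z. Zhao, Global uniform in $N$ estimates for solutions of a system of Hartree--Fock--Bogoliubov type in the case $\beta<1$, arXiv:2203.05447.
\bibitem{CLS} J. Chong, J. Lee and Z. Sun, Quantitative derivation of the two-component Gross--Pitaevskii equation in the hard-core limit with uniform-in-time convergence rate, arXiv:2501.18787.
\bibitem{CM} S. Cuccagna and M. Maeda, On small energy stabilization in the NLS with a trapping potential, \emph{Anal. PDE} 8 (2015).
\bibitem{DG} J. Derezi\'nski and C. G\'erard, \emph{Scattering Theory of Classical and Quantum $N$-Particle Systems}, Springer, 1997.
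\bibitem{ESY} L. Erd\H os, B. Schlein and H.-T. Yau, Derivation of the Gross--Pitaevskii equation for the dynamics of Bose--Einstein condensate, \emph{Ann. of Math.} 172 (2010).
\bibitem{EV} M. Escobedo and J. J. L. Vel\'azquez, Finite time blow-up and condensation for the bosonic Nordheim equation, \emph{Invent. Math.} 200 (2015).
\bibitem{FH1} R. Froese and I. Herbst, A new proof of the Mourre estimate, \emph{Duke Math. J.} 49 (1982).
\bibitem{FH2} R. Froese and I. Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, \emph{Comm. Math. Phys.} 87 (1982).
\bibitem{FGS} J. Fr\"ohlich, M. Griesemer and B. Schlein, Asymptotic completeness for Rayleigh scattering, \emph{Ann. Henri Poincar\'e} 3 (2002).
\bibitem{Gr} G. M. Graf, Asymptotic completeness for $N$-body short-range quantum systems: a new proof, \emph{Comm. Math. Phys.} 132 (1990).
\bibitem{GM} M. Grillakis and M. Machedon, Pair excitations and the mean field approximation of interacting bosons, II, \emph{Comm. Partial Differential Equations} 42 (2017).
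\bibitem{Hu} X. Huang, Global uniform in $N$ estimates for solutions of a system of Hartree--Fock--Bogoliubov type in the Gross--Pitaevskii regime, arXiv preprint, June 2022.
\bibitem{KKR} J. Kempe, A. Kitaev and O. Regev, The complexity of the local Hamiltonian problem, \emph{SIAM J. Comput.} 35 (2006).
\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, \emph{Invent. Math.} 212 (2018).
\bibitem{LNR} M. Lewin, P. T. Nam and N. Rougerie, Derivation of Hartree's theory for generic mean-field Bose systems, \emph{Adv. Math.} 254 (2014).
\bibitem{LS} E. H. Lieb and R. Seiringer, Proof of Bose--Einstein condensation for dilute trapped gases, \emph{Phys. Rev. Lett.} 88 (2002).
\bibitem{LSY} E. H. Lieb, R. Seiringer and J. Yngvason, Bosons in a trap: a rigorous derivation of the Gross--Pitaevskii energy functional, \emph{Phys. Rev. A} 61 (2000).
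\bibitem{NRaS} P. T. Nam, S. Rademacher and A. Soffer, Dispersive estimates and long-time validity for Bogoliubov dynamics of interacting Bose gases, arXiv:2511.12748.
\bibitem{NRS} P. T. Nam, N. Rougerie and R. Seiringer, Ground states of large bosonic systems: the Gross--Pitaevskii limit revisited, \emph{Anal. PDE} 9 (2016).
\bibitem{PSS} P. Perry, I. M. Sigal and B. Simon, Spectral analysis of $N$-body Schr\"odinger operators, \emph{Ann. of Math.} 114 (1981).
\bibitem{P} P. Pickl, Derivation of the time dependent Gross--Pitaevskii equation with external fields, \emph{Rev. Math. Phys.} 27 (2015).
\bibitem{RS} M. Reed and B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press, 1978.
\bibitem{SS} I. M. Sigal and A. Soffer, The $N$-particle scattering problem: asymptotic completeness for short-range systems, \emph{Ann. of Math.} 126 (1987).
\bibitem{SW} A. Soffer and M. I. Weinstein, Selection of the ground state for nonlinear Schr\"odinger equations, \emph{Rev. Math. Phys.} 16 (2004).
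\bibitem{TY} T.-P. Tsai and H.-T. Yau, Relaxation of excited states in nonlinear Schr\"odinger equations, \emph{Int. Math. Res. Not.} (2002).
\end{thebibliography}
\end{document}
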